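\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=24cm,centering]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Burgess bounds for quadratic polynomials]{Burgess bounds for character sums with quadratic polynomial arguments and applications}
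\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a non-principal character $\chi$ modulo a large prime $p$, we obtain a power saving in
\[
\sum_{M_1<x_1\le M_1+H_1}\ \sum_{M_2<x_2\le M_2+H_2}\chi(f(x_1,x_2))
\]
as soon as $H_1H_2\ge p^{1/2+\varepsilon}$ and $H_1,H_2\ge p^{\varepsilon}$. The bound is uniform in $M_1,M_2$ and in the absolutely irreducible quadratic polynomial $f\in\F_p[X_1,X_2]$.

As a consequence, the Burgess range $p^{1/4+\varepsilon}$ is admissible for every quadratic polynomial, in any number of variables, which is not a polynomial in a single linear form. This settles the quadratic case of a question of Pierce and Xu (2020), and does so without assuming homogeneity.
\end{abstract}

\keywords{Short character sums, Burgess bound, quadratic polynomials}
\subjclass[2020]{11L40, 11D79, 11H06}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

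\subsection{Set-up}

In all that follows, $\chi$ is a non-principal multiplicative character modulo a large prime $p$. For $F\in\F_p[X_1,\dots,X_n]$ and a bounded set $\cC\subset\R^n$, put
\[
S_\chi(F;\cC)=\sum_{x\in\cC\cap\Z^n}\chi(F(x)).
\]
We take for $\cC$ a box
\begin{equation}\label{eq:box}
\cB=(M_1,M_1+H_1]\times\dots\times(M_n,M_n+H_n],
\end{equation}
or a convex subset of it, and we ask for bounds which depend neither on the position of $\cB$ nor on the coefficients of $F$.

The model is the inequality of Burgess: for each fixed integer $r\ge1$,
\begin{equation}\label{eq:Burgess}
\sum_{M<x\le M+H}\chi(x)\ll H^{1-\frac1r}p^{\frac{r+1}{4r^2}}\log p,
\end{equation}
see~\cite[Theorem~12.6]{IK04}. It is non-trivial for $H\ge p^{1/4+\varepsilon}$, whereas completing the sum requires $H\ge p^{1/2+\varepsilon}$.

For binary quadratic forms, Davenport and Lewis~\cite{DL63} and Burgess~\cite{Bu68} reached sides of length $p^{1/3+\varepsilon}$. Chang~\cite{Ch09} lowered this to $p^{1/4+\varepsilon}$, and Heath-Brown~\cite{HB16} extended her theorem to square-free moduli. The exponent $1/4$ is also known for products of $n$ independent linear forms over $\overline{\F}_p$, by work of Bourgain and Chang~\cite{BC10}, Konyagin~\cite{Ko10} and Chu~\cite{Chu25}. For general forms in $n$ variables, Pierce and Xu~\cite{PX20} obtained the exponent $\frac12-\frac1{2(n+1)}$.

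All of these results rely on homogeneity. Special inhomogeneous polynomials, such as $X_1X_2+a$, have a long history~\cite{Ka08}, and Fouvry, Shparlinski and Xi~\cite{FSX26} treat $g(X_1)+X_2X_3$ near the origin, for fixed $g\in\Z[X]$ of small degree. Recently Chu~\cite{Chu26} applied the Burgess method to a large class of inhomogeneous polynomials of degree $k$ in many variables, with the exponent $1/(k-1)$. Her argument does not go below $p^{1/2}$ when $k=2$. We know of no published bound below that length for a general quadratic polynomial in two variables.

Our first result gives for such polynomials the same saving as~\eqref{eq:Burgess}, with $H$ equal to the geometric mean of the sides.

\begin{theorem}\label{thm:main}
Fix an integer $r\ge31$. Let $f\in\F_p[X_1,X_2]$ be absolutely irreducible of degree $2$, and let $\cC$ be a convex subset of a rectangle~\eqref{eq:box} with
\[
H_1,H_2\ge p^{\frac1r}\qquad\text{and}\qquad H_1H_2\le p^{\frac12+\frac3{4r}}.
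\]
Then
\[
|S_\chi(f;\cC)|\le (H_1H_2)^{1-\frac1{2r}}p^{\frac{r+1}{4r^2}+o(1)}.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $p$ is large enough, $f\in\F_p[X_1,X_2]$ is absolutely irreducible of degree $2$, and $\cC$ is a convex subset of a rectangle~\eqref{eq:box} with
\[
H_1,H_2\ge p^{\varepsilon}\qquad\text{and}\qquad H_1H_2\ge p^{\frac12+\varepsilon},
\]
then $|S_\chi(f;\cC)|\le H_1H_2p^{-\delta}$.
\end{corollary}

\begin{remark}
For squares, the condition on the area is the Burgess range. For very thin rectangles it approaches the range $H_1\ge p^{1/2+\varepsilon}$ which completion gives for one variable.
\end{remark}

The proof begins with a shift $x\mapsto x+tu$ by multiples of a vector, as in~\cite{Ch09,HB16} and, for inhomogeneous polynomials, in~\cite{Chu26}. One must then count pairs of parametrised lines on which $f$ restricts to proportional polynomials. For a binary form this is a multiplicative energy, but no such description is available for general $f$.

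Our main task is to show that this count is still of diagonal order. When the two directions are fixed, the solutions lie on modular hyperbolas, which can be lifted to $\Z$ unless a certain lattice is very unbalanced. Directions with an unbalanced lattice are shown to be rare. For this we turn a congruence into an equation with one more variable and use divisibility, a device employed for related second moments in~\cite{FM98,HB16,FSX26}.

\subsection{Quadratic polynomials in several variables}

Pierce and Xu~\cite[Section~1.3.2]{PX20} ask whether their exponent can be replaced by $1/4$ for all admissible forms. In degree $2$, the admissible forms in $n\ge2$ variables are the non-singular ones. Their exponent is $3/8$ for $n=3$ and tends to $1/2$ as $n$ grows. For ternary quadratic forms summed over a ball at the origin, Heath-Brown~\cite[Section~1]{HB16} obtains $1/3$ and reports that he could not go further.

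We answer the question for degree $2$ in every dimension.

\begin{theorem}\label{thm:many}
Fix $n\ge2$ and $\varepsilon>0$. Let $F\in\F_p[X_1,\dots,X_n]$ be of degree $2$, and assume that $F$ is not of the form $g(L(X_1,\dots,X_n))$ with $g\in\F_p[X]$ and a linear form $L$. If all the sides of the box~\eqref{eq:box} are at least $p^{1/4+\varepsilon}$, then
\[
S_\chi(F;\cB)\ll H_1\cdots H_n\,p^{-\delta},
\]
where $\delta>0$ depends only on $\varepsilon$.
\end{theorem}

\begin{remark}
The example $F=X_1X_2$ shows that the exponent $1/4$ cannot be lowered without extending the range of~\eqref{eq:Burgess} for arbitrary $M$. The excluded polynomials include $X_1^2+a$, for which the problem is the open one-variable problem mentioned in~\cite{Chu26}.
\end{remark}

\subsection{Some applications}

Theorem~\ref{thm:many} locates squares and primitive roots among the values of $F$.

\begin{corollary}\label{cor:appl}
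Let $F$ and $\cB$ be as in Theorem~\ref{thm:many}, and put $N=\sharp(\cB\cap\Z^n)$. The numbers of $x\in\cB\cap\Z^n$ for which $F(x)$ is a quadratic residue, respectively a primitive root, are
\[
\frac12N+O(Np^{-\delta})\qquad\text{and}\qquad\frac{\varphi(p-1)}{p-1}N+O(Np^{-\delta}),
\]
where $\delta>0$ depends only on $\varepsilon$.
\end{corollary}

For instance, for large $p$ every element of $\F_p$ can be written as $x^2+y^2+z^2$ with $x$ and $y$ in any two prescribed intervals of length $p^{1/4+\varepsilon}$.

\section{Preliminaries}

\subsection{Notation and conventions}\label{sec:notation}

Implied constants, and the rate at which $o(1)$ tends to $0$ as $p\to\infty$, depend only on parameters declared to be fixed. They never depend on $\chi$ or on the polynomial. We freely use that a non-zero integer of size $p^{O(1)}$ has at most $p^{o(1)}$ divisors. For $x,y$ in $\R^2$ or $\F_p^2$, we write $x\wedge y=x_1y_2-x_2y_1$.

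Let $f\in\F_p[X_1,X_2]$ have degree $2$. We denote its quadratic part by $q$, and by $b$ the symmetric bilinear form with $q(x)=b(x,x)$. If $q$ is non-degenerate, then
\begin{equation}\label{eq:central}
f(x)=q(x+\xi)+\lambda,\qquad \xi\in\F_p^2,\quad \lambda\in\F_p,
\end{equation}
and $f$ is absolutely irreducible exactly when $\lambda\ne0$. Otherwise there are linear forms $L\neq0$ and $L'$ with
\begin{equation}\label{eq:parabola}
f(x)=\lambda\left(L(x)^2+2L'(x)+\lambda'\right),\qquad\lambda\in\F_p^*,\quad\lambda'\in\F_p,
\end{equation}
and $f$ is absolutely irreducible exactly when $L$ and $L'$ are independent.

We need two standard facts on Euclidean lattices.
\begin{itemize}
\item[(L1)] A plane lattice of covolume $\Delta$ has $O(1+R^2/\Delta)$ pairwise non-proportional vectors of length at most $R$.
\item[(L2)] A lattice of rank $3$ and covolume $\Delta$ has a basis with lengths $\mu_1\le\mu_2\le\mu_3$ such that $\mu_1\mu_2\mu_3\ll\Delta$, and such that any vector of length at most $R$ has coordinates $n_i\ll R/\mu_i$; see the proof of~\cite[Lemma~5]{Da63}.
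\end{itemize}

\subsection{Moments of character sums}

The first estimate is essentially the one used in~\cite{Ch09,HB16}.

\begin{lemma}\label{lm:moment}
Fix an integer $\nu\ge1$. For $1\le T<p$ and complex numbers $|\alpha_t|\le1$, we have
\[
\sum_{\beta,\gamma\in\F_p}\Bigl|\sum_{1\le t\le T}\alpha_t\chi(t^2+2\beta t+\gamma)\Bigr|^{2\nu}\ll T^\nu p^2+T^{2\nu}p.
\]
\end{lemma}

\begin{proof}
A monic quadratic polynomial in $t$ equals $(t+y)(t+z)$ with $y,z\in\F_p$, or $(t+z)(t+z^p)$ with $z\in\F_{p^2}$. Hence the sum is at most
\[
\sum_{y,z\in\F_p}\Bigl|\sum_t\alpha_t\chi(t+y)\chi(t+z)\Bigr|^{2\nu}+\sum_{z\in\F_{p^2}}\Bigl|\sum_t\alpha_t\widetilde\chi(t+z)\Bigr|^{2\nu},
\]
where $\widetilde\chi$ is the non-principal character obtained by composing $\chi$ with the norm. Expand the powers. If some entry of $(t_1,\dots,t_{2\nu})$ occurs exactly once, both complete sums are $O(p)$ by Weil's theorem~\cite[Theorem~11.23]{IK04}. The $O(T^\nu)$ other tuples contribute $O(p^2)$ each.
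\end{proof}

We also use two fourth moments, in which $\psi$ runs over the multiplicative characters modulo $p$ and $\psi_0$ is the principal one. The first is due to Ayyad, Cochrane and Zheng~\cite[Theorem~2]{ACZ96}. The second follows by orthogonality from the bound of Alsetri and Shao~\cite[Theorem~1.2]{AS25} for the multiplicative energy of a progression of rank $2$.

\begin{lemma}\label{lm:fourth}
For $1\le M<p$ we have
\[
\frac1{p-1}\sum_{\psi\ne\psi_0}\Bigl|\sum_{1\le m\le M}\psi(m)\Bigr|^4\ll M^2(\log p)^2.
\]
If $\cA=\{a_1x_1+a_2x_2:\ x_i\in I_i\}\subseteq\F_p$, with $a_1,a_2\in\F_p^*$ and intervals $I_1,I_2\subset\Z$, then
\[
\frac1{p-1}\sum_{\psi}\Bigl|\sum_{a\in\cA}\psi(a)\Bigr|^4\ll\Bigl((\sharp\cA)^2+\frac{(\sharp\cA)^4}p\Bigr)\log p.
\]
\end{lemma}

\subsection{Bounding the number of points on conics}

The next statement is classical. After completing the square it is~\cite[Lemma~3.5]{VW95}, and for multiples of $X_1X_2$ it is the divisor bound.

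\begin{lemma}\label{lm:Pell}
Let $Q$ be an integral binary quadratic form of non-zero discriminant, and let $R\ne0$ be an integer. If $R$ and the coefficients of $Q$ are of size $p^{O(1)}$, then $Q(x)=R$ has at most $p^{o(1)}$ solutions $x\in\Z^2$ of size $p^{O(1)}$.
\end{lemma}

We transfer this to $\F_p$ with the simplest case of the determinant method of Bombieri and Pila~\cite{BP89}. Related bounds can be found in~\cite{CG11,Zu11}. We need uniformity in all the coefficients.

\begin{lemma}\label{lm:conic}
Let $G\in\F_p[X_1,X_2]$ be absolutely irreducible of degree $2$, with non-degenerate quadratic part, and let $0<L_2\le L_1\le p/3$. Then $G$ has at most
\[
\left(1+L_1L_2p^{-1/4}\right)p^{o(1)}
\]
zeros $(n_1,n_2)\in\Z^2$ with $|n_1|\le L_1$ and $|n_2|\le L_2$.
\end{lemma}

\begin{proof}
The points in question are distinct modulo $p$. If $L_2<1$ they lie on a line, so there are at most two. Otherwise we cover them with $O(1+L_1L_2p^{-1/4})$ rectangles having integer sides $l_1,l_2$ with $l_1l_2\le p^{1/4}/6$. Consider one which contains at least five zeros. After a translation it is given by $0\le n_i<l_i$.

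Attach to each zero the row $(1,n_1,n_2,n_1^2,n_1n_2,n_2^2)$. The determinant of any six rows is divisible by $p$, and its absolute value is at most $720(l_1l_2)^4<p$. It therefore vanishes. By Cramer's rule, all the zeros lie on a curve $G^*=0$, where $G^*\in\Z[X_1,X_2]$ has degree at most $2$ and coprime coefficients of size $p^{O(1)}$.

The reduction of $G^*$ is non-zero and has five zeros in common with $G$. By B\'ezout's theorem it is a constant multiple of $G$. So the conic $G^*=0$ is non-singular, and the quadratic part $Q$ of $G^*$ has discriminant $d\ne0$. Moving the centre to the origin gives
\[
d^2G^*(n_1,n_2)=Q(dn_1-c_1,dn_2-c_2)-R
\]
with integers $c_1$, $c_2$ and $R\ne0$ of size $p^{O(1)}$. Lemma~\ref{lm:Pell} now applies.
\end{proof}

\subsection{Counting orthogonal vectors modulo $p$}\label{sec:orth}

For the rest of Section~2, we are given real numbers $\vartheta$, $T$, $U$, $H$ with
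\begin{equation}\label{eq:param}
1\le\vartheta\le U,\qquad 1\le T\le p^{1/60},\qquad TU^4\le p/\log p,\qquad H=TU.
\end{equation}
We measure lengths in $\R^2$ by
\[
\|x\|=\left(\vartheta^{-2}x_1^2+\vartheta^2x_2^2\right)^{1/2},
\]
and give $\R^4=\R^2\times\R^2$ the product Euclidean structure. Then $\Z^2$ and $\Z^4$ have covolume $1$, and the linear form $y\mapsto w\wedge y$ has norm $\|w\|$. A non-zero integer vector has length at least $1/\vartheta\ge1/U$. The only primitive vectors of $\Z^2$ which can have length less than $1$ are $\pm(1,0)$. Since $16U^2<p$, we also have the following.
\begin{itemize}
\item[(P)] Two primitive vectors of $\Z^2$ of length at most $4U$ which are proportional modulo $p$ are equal up to sign.
\end{itemize}

Let $c_0>0$ be a small absolute constant, and put
\begin{align*}
\cU&=\{u\in\Z^2\text{ primitive}:\ c_0U\le\|u\|\le2U,\ q(u)\ne0\},\\
\cX&=\{x\in\Z^2:\ \|x\|\le4H\}.
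\end{align*}
Then $\sharp\cU\ll U^2$ and $\sharp\cX\ll H^2$. As $H\vartheta\le TU^2=o(p)$, integer vectors of length $O(H)$ are distinct modulo $p$.

\begin{lemma}\label{lm:fixed-s}
Assume that $q$ is non-degenerate. Let $0<V\le p$, and let $s$ be an integer with $p\nmid s$. There are at most $(1+UVp^{-1/3})p^{o(1)}$ vectors $u\in\cU$ for which some $v\in\Z^2$ satisfies
\[
\|v\|\le V,\qquad b(u,v)=0,\qquad v\wedge u=s.
\]
\end{lemma}

\begin{proof}
The integral symmetric bilinear forms $(b_{ij})$ whose reduction lies in $\F_pb$ make up a lattice of index $p^2$ in $\Z^3$. By Minkowski's theorem it has an element $b^*$, primitive in this lattice, with
\[
|b^*_{11}|\le\vartheta^{-2}p^{2/3},\qquad|b^*_{12}|\le p^{2/3},\qquad|b^*_{22}|\le\vartheta^2p^{2/3}.
\]
Thus $|b^*(x,y)|\le2p^{2/3}\|x\|\|y\|$. For $u$ and $v$ as in the statement, we get
\[
b^*(u,v)=kp,\qquad k\in\Z,\quad |k|\le4UVp^{-1/3}.
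\]
It suffices to show that each $k$ gives at most $p^{o(1)}$ vectors $u$.

Suppose first that $b^*$ is non-zero modulo $p$. Then $p\nmid\det b^*$, so the right-hand side of the identity
\[
b^*(u,u)\,b^*(v,v)=k^2p^2+s^2\det b^*
\]
is not zero. This leaves $p^{o(1)}$ values for $b^*(u,u)$, and we conclude by Lemma~\ref{lm:Pell}.

Suppose next that $b^*=pb_1$. By primitivity, the reduction of $b_1$ is not in $\F_pb$. Consider the bilinear form
\[
b_2(x,y)=sb_1(x,y)-k(y\wedge x)
\]
over $\F_p$, and write it as $b(\Theta x,y)$ with an endomorphism $\Theta$ of $\F_p^2$. Its symmetric part is $sb_1$, so $\Theta$ is not a scalar. Both $b_2(u,\cdot)$ and $b(u,\cdot)$ vanish at $v$, which is non-zero modulo $p$. Hence $u$ lies on one of the at most two eigenlines of $\Theta$. By (P) there are at most four such $u$.
\end{proof}

Let $\cN(W)$ be the number of pairs $(u,u')\in\cU^2$ for which there are $w,w'\in\Z^2$ with $\|w\|,\|w'\|\le W$ and
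\begin{equation}\label{eq:ww}
b(u,w)=b(u',w')=0,\qquad w\wedge u=w'\wedge u'\not\equiv0\pmod p.
\end{equation}
The equality of the two wedge products is meant in $\Z$.

\begin{lemma}\label{lm:rare}
Assume that $q$ is non-degenerate. For $0<W\le2T^2p^{1/2}$ we have
\[
\cN(W)\le T^4UWp^{1/6+o(1)}.
\]
\end{lemma}

\begin{proof}
Write $w=gv$ and $w'=g'v'$, with positive integers $g,g'$ and primitive $v,v'$. Since $p\nmid gg'$, we have $b(u,v)=b(u',v')=0$. By symmetry we may assume $\|v'\|\le\|v\|$. At the cost of a factor $O(\log p)$ we may also assume $V\le\|v\|<2V$, where $1/U\le V\le W$.

Let $R$ be the number of possible pairs $(u,v)$. By (P), the vector $v$ determines $u$ up to sign. For given $u$, the vector $v$ lies in a lattice of covolume $p$. So (L1) yields
\[
R\ll1+V^2\qquad\text{and}\qquad R\ll U^2(1+V^2/p)\ll T^4U^2.
\]
The first bound for $V\le U$ and the second for $V>U$ show that $R/V\ll T^4U$.

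There are at most $W/V$ values of $g$. Once $u$, $v$ and $g$ are chosen, $v'\wedge u'$ is one of the $p^{o(1)}$ divisors of $w\wedge u$. Lemma~\ref{lm:fixed-s} then leaves at most $(1+UVp^{-1/3})p^{o(1)}$ vectors $u'$. The total is at most
\[
R\,\frac WV\left(1+UVp^{-1/3}\right)p^{o(1)}\le T^4UW\left(1+U^2p^{-1/3}\right)p^{o(1)},
\]
and it remains to note that $U^2\le p^{1/2}$.
\end{proof}

\subsection{Counting lines with proportional restrictions}

For $\beta,\gamma\in\F_p$, let $\varrho(\beta,\gamma)$ be the number of $(u,x)\in\cU\times\cX$ such that
\begin{equation}\label{eq:restriction}
f(x+tu)=q(u)(t^2+2\beta t+\gamma)
\end{equation}
identically in $t$. Each pair $(u,x)$ is counted exactly once, so
\begin{equation}\label{eq:first}
\sum_{\beta,\gamma\in\F_p}\varrho(\beta,\gamma)\ll H^2U^2.
\end{equation}
The next two lemmas give almost the same bound for
\[
\fR=\sum_{\beta,\gamma\in\F_p}\varrho(\beta,\gamma)^2.
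\]
We write $\fR=\sum_{u,u'\in\cU}Z(u,u')$, where $Z(u,u')$ counts the $(x,x')\in\cX^2$ for which $(u,x)$ and $(u',x')$ give the same $(\beta,\gamma)$.

\begin{lemma}\label{lm:central}
Assume~\eqref{eq:param}. If $f$ is absolutely irreducible and $q$ is non-degenerate, then $\fR\le H^2U^2p^{o(1)}$.
\end{lemma}

\begin{proof}
Write $f$ as in~\eqref{eq:central} and put $D=\det b$. The identity
\[
q(u)q(z)-b(u,z)^2=D(u\wedge z)^2
\]
shows that~\eqref{eq:restriction} amounts to
\begin{equation}\label{eq:beta-gamma}
\beta=\frac{b(u,x+\xi)}{q(u)},\qquad\gamma-\beta^2=D\eta^2+\frac\lambda{q(u)},\qquad\text{where}\quad\eta=\frac{u\wedge(x+\xi)}{q(u)}.
\end{equation}
We let $\eta'$ be the corresponding quantity for $(u',x')$.

\underline{Step 1:} We dispose of the pairs with $q(u)=q(u')$. The linear forms $b(u',\cdot)$ and $u'\wedge\cdot$ are independent modulo $p$. By~\eqref{eq:beta-gamma}, each $x$ therefore leaves at most two choices for $x'$, and $Z(u,u')\ll H^2$. It is enough to show that there are $O(U^2\log p)$ such pairs.

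We may assume $u'\ne\pm u$. Write $u-u'=gv$ and $u+u'=g'v'$, with primitive $v,v'$ and integers
\[
1\le g\le4U/\|v\|<p,\qquad 1\le g'\le4U/\|v'\|<p.
\]
Then $b(v,v')=0$, so by (P) each of $v,v'$ determines the other up to sign. A given $(v,v')$ accounts for at most $16U^2/(\|v\|\|v'\|)$ pairs $(u,u')$. Since $v$ and $v'$ are not proportional, $\|v\|\|v'\|\ge1$. Hence the $O(1)$ cases in which $v$ or $v'$ has length less than $1$ contribute $O(U^2)$. By (L1), the other cases contribute
\[
\ll U^2\sum_{\substack{v\text{ primitive}\\ 1\le\|v\|\le4U}}\|v\|^{-2}\ll U^2\log p.
\]

\underline{Step 2:} Now fix $\bu=(u,u')$ with $q(u)\ne q(u')$. We attach a lattice to $\bu$. Put
\[
\ell(y,y')=\frac{b(u,y)}{q(u)}-\frac{b(u',y')}{q(u')},\qquad\Lambda=\{\by\in\Z^4:\ \ell(\by)=0\}.
\]
Then $\Lambda$ has index $p$ and contains the primitive vector $\bu$. Its orthogonal projection along $\bu$ is a lattice of rank $3$ and covolume $p/\|\bu\|\ll p/U$. Choose a basis of this projection as in (L2), with lengths $\mu_1\le\mu_2\le\mu_3$, and lift it to $\bv_1,\bv_2,\bv_3\in\Lambda$. Together with $\bu$, these vectors form a basis of $\Lambda$.

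Define $w,w'\in\Z^2$ by
\[
\omega(\by)=\det(\bu,\bv_1,\bv_2,\by)=w\wedge y-w'\wedge y',\qquad\by=(y,y'),
\]
and let $W=\|(w,w')\|$ be the norm of $\omega$. Since $\omega(\bu)=0$ and $\omega(\bv_3)=\pm p$, we have
\begin{equation}\label{eq:W}
p/\mu_3\le W\le\|\bu\|\mu_1\mu_2\ll U^{1/3}p^{2/3}.
\end{equation}
In particular $0<W<p/U$ by~\eqref{eq:param}, so $\omega$ is non-zero modulo $p$. As $\omega$ vanishes modulo $p$ on $\Lambda$, its reduction is a non-zero multiple of $\ell$. Evaluating at $(w,0)$, $(0,w')$, $\bu$ and $(u,0)$ shows that $w$ and $w'$ satisfy~\eqref{eq:ww}.

It also follows that $\bu,\bv_1,\bv_2$ are independent modulo $p$. On the hyperplane $\ell=0$ of $\F_p^4$, the map
\[
\pi(y,y')=(u\wedge y,\,u'\wedge y')
\]
has kernel $\F_p\bu$. Hence $\pi(\bv_1)$ and $\pi(\bv_2)$ are independent modulo $p$. In particular $\pi(\bv_1)$ is a non-zero integer vector, which together with $\pi(\bu)=0$ gives $\mu_1\gg1/U$.

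\underline{Step 3:} We bound $Z(u,u')$, assuming that it counts at least one vector $\bx_0$. By the first equation in~\eqref{eq:beta-gamma}, every vector which it counts has the form
\[
(x,x')=\bx_0+n_0\bu+n_1\bv_1+n_2\bv_2+n_3\bv_3,
\]
with integers $n_i$ such that $n_i\ll H/\mu_i$ for $i=1,2,3$. For given $n_1,n_2,n_3$ there are $O(T)$ values of $n_0$, and $(\eta,\eta')$ does not depend on $n_0$. The second equation in~\eqref{eq:beta-gamma} gives
\[
\eta^2-\eta'^2=\frac\lambda D\Bigl(\frac1{q(u')}-\frac1{q(u)}\Bigr)\ne0.
\]
For fixed $n_3$, the map $(n_1,n_2)\mapsto(\eta,\eta')$ is an affine bijection of $\F_p^2$ by Step~2. So $(n_1,n_2)$ lies on a conic of the kind considered in Lemma~\ref{lm:conic}. That lemma applies because $H/\mu_1\ll HU=o(p)$. Using~\eqref{eq:W}, we obtain
\begin{equation}\label{eq:Z}
Z(u,u')\le T\Bigl(1+\frac{HW}p\Bigr)\Bigl(1+\frac{W_0}W\Bigr)p^{o(1)},\qquad W_0=H^2Up^{-1/4}.
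\end{equation}

\underline{Step 4:} We sum over $(u,u')$. By~\eqref{eq:W} we have $HW/p\ll T(U^4/p)^{1/3}\le T$. So the pairs with $W>W_0$ contribute at most $U^4T^2p^{o(1)}=H^2U^2p^{o(1)}$.

For the remaining pairs, note that
\[
W_0\le T^2p^{1/2}\qquad\text{and}\qquad HW_0\le T^3p^{3/4}\le p.
\]
Thus~\eqref{eq:Z} becomes $Z(u,u')\le TW_0W^{-1}p^{o(1)}$. We split the range $1/U\le W\le W_0$ dyadically and apply Lemma~\ref{lm:rare}. These pairs contribute at most
\[
T^5UW_0p^{1/6+o(1)}=H^2U^2T^5p^{-1/12+o(1)},
\]
which is acceptable since $T\le p^{1/60}$.
\end{proof}

\begin{lemma}\label{lm:parabola}
Assume~\eqref{eq:param}. If $f$ is absolutely irreducible, $q$ is degenerate and $q(1,0)\ne0$, then $\fR\le H^2U^2p^{o(1)}$.
\end{lemma}

\begin{proof}
\underline{Step 1:} Write $f$ as in~\eqref{eq:parabola}. There is $D\in\F_p^*$ with
\[
L(u)L'(x)-L'(u)L(x)=D(u\wedge x),
\]
and~\eqref{eq:restriction} amounts to
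\[
\beta=\frac{L(x)}{L(u)}+\frac{L'(u)}{L(u)^2},\qquad\gamma-\beta^2=2D\frac{u\wedge x}{L(u)^3}+\frac{\lambda'}{L(u)^2}-\frac{L'(u)^2}{L(u)^4}.
\]
Both expressions are affine in $x$. For each $(u,u')$, subtract one solution $(x,x')$ from all the others. This bounds $\fR$ by the number of $u,u'\in\cU$ and $x,x'\in\Z^2$ with $\|x\|,\|x'\|\le8H$ and
\begin{equation}\label{eq:system}
\frac{L(x)}{L(u)}=\frac{L(x')}{L(u')},\qquad\frac m{L(u)^3}=\frac{m'}{L(u')^3},
\end{equation}
where $m=u\wedge x$ and $m'=u'\wedge x'$. Note that $|m|,|m'|\le16HU<p$.

Given $u,u',m,m'$, the vector $x$ is determined modulo $\Z u$, so it has $O(T)$ values. After that $L(x')$ and $u'\wedge x'$ are known, and they determine $x'$. In particular, the solutions with $m=m'=0$ contribute $O(TU^4)=O(H^2U^2)$. For all other solutions we have $mm'\ne0$.

Let $e$ be a shortest non-zero integer vector with $L(e)=0$. Then $\|e\|\ll p^{1/2}$, so $e\notin p\Z^2$, and by minimality $e$ is primitive. Since $L(1,0)\ne0$, we have $\sigma=\|e\|\ge1$. The system~\eqref{eq:system} is unchanged when $L$ is rescaled, so we may assume $L(x)=e\wedge x$.

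\underline{Step 2:} Suppose that $\sigma\ge6U$. Then $L$ is injective on the integer points with $|u_1|\le2U\vartheta$ and $|u_2|\le2U/\vartheta$, a set which contains $\cU$. Its image is a progression $\cA$ as in Lemma~\ref{lm:fourth}, with $\sharp\cA\ll U^2\le p^{1/2}$. The number of $(u,u',m,m')$ satisfying the second equation in~\eqref{eq:system} is
\[
\frac1{p-1}\sum_\psi\Bigl|\sum_{0<|m|\le16HU}\psi(m)\Bigr|^2\Bigl|\sum_{u\in\cU}\psi^3(L(u))\Bigr|^2.
\]
We separate $\psi_0$ and apply Cauchy's inequality to the rest. The map $\psi\mapsto\psi^3$ is at most three-to-one. The fourth moment over all $\psi$ counts solutions of an equation, so it can only grow when $L(\cU)$ is replaced by $\cA$. Lemma~\ref{lm:fourth} therefore bounds the last expression by $O(H^2U^6/p)+HU^3p^{o(1)}$. Multiplying by $T$ and using $TU^4\le p$ gives the result in this case.

\underline{Step 3:} Suppose now that $1\le\sigma<6U$. We first lift~\eqref{eq:system} to $\Z$. Its first equation says that $p$ divides the integer
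\[
(e\wedge x)(e\wedge u')-(e\wedge x')(e\wedge u)\ll\sigma^2HU\ll TU^4.
\]
By~\eqref{eq:param} this integer vanishes. Hence
\[
e\wedge u=gk,\quad e\wedge u'=gk',\quad e\wedge x=hk,\quad e\wedge x'=hk',
\]
where $k,k'$ are coprime non-zero integers and $g,h$ are integers with
\[
1\le g\le2\sigma U/K,\qquad|h|\le8\sigma H/K,\qquad K=\max\{|k|,|k'|\}.
\]

The vectors $hu-gx$ and $hu'-gx'$ are parallel to $e$, so
\begin{equation}\label{eq:nn}
hu-gx=ne,\qquad hu'-gx'=n'e
\end{equation}
with integers $n,n'\ll HU/K$. Taking wedge products with $u$ and $u'$ gives $m=kn$ and $m'=k'n'$. The second equation in~\eqref{eq:system} now says that $p$ divides
\[
nk'^2-n'k^2\ll HUK\ll TU^4,
\]
so this integer vanishes too. Therefore $n=jk^2$ and $n'=jk'^2$, where $0<|j|\ll HU/K^3$.

Put $d=\gcd(g,h)$ and $(g,h)=d(g_0,h_0)$. By~\eqref{eq:nn}, $d$ divides $n$ and $n'$, and hence $d\mid j$.

\underline{Step 4:} Fix $k$ and $k'$. Two pairs $(u,x)$ with the same $g,h,j$ differ by $(ie,i'e)$, where $hi=gi'$, $i\ll U$ and $i'\ll H$. So for given $g,h,j$ there are $O(1+\Phi)$ pairs $(u,x)$, and likewise $O(1+\Phi)$ pairs $(u',x')$, where
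\[
\Phi=\min\{U/g_0,\,H/|h_0|\}.
\]

If $\Phi\le1$, we choose $g$, $h$, $u$ and $x$ in this order. They determine $j$, and so leave $O(1)$ choices for $(u',x')$. Such solutions number
\[
\ll\frac{\sigma U}K\cdot\frac{\sigma H}K\cdot\frac U\sigma\cdot\frac H\sigma=\frac{H^2U^2}{K^2}.
\]

If $\Phi>1$, we choose $d,j,g_0,h_0$ first. Splitting at $|h_0|=Tg_0$ shows that $\sum_{h_0\in\Z}\Phi^2\ll HU/g_0$. Such solutions therefore number
\[
\ll\sum_{d\le p}\frac{HU}{K^3d}\sum_{g_0\le p}\frac{HU}{g_0}\ll\frac{H^2U^2}{K^3}(\log p)^2.
\]
There are $O(K)$ pairs $(k,k')$ for each $K\le p$, and summing over $K$ finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}

\subsection{Amplification via shifts along lines}

We may assume $H_1\ge H_2$, and we put
\[
H=(H_1H_2)^{1/2},\qquad\vartheta=(H_1/H_2)^{1/2}.
\]
We have to prove that
\begin{equation}\label{eq:goal}
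|S_\chi(f;\cC)|\le H^{2-\frac1r}p^{\frac{r+1}{4r^2}+o(1)}.
\end{equation}

If $q$ is degenerate and $q(1,0)=0$, then $f=cX_1+g(X_2)$ with $c\ne0$. In this case~\eqref{eq:goal} follows by applying~\eqref{eq:Burgess} on each horizontal line, since $H_1\ge H$. So we assume from now on that $f$ is as in Lemma~\ref{lm:central} or Lemma~\ref{lm:parabola}.

Let $T$ be a positive integer, to be chosen so that~\eqref{eq:param} holds with $U=H/T$ and so that $U\to\infty$. We use the notation of Section~\ref{sec:orth}. The hypotheses on $f$ are invariant under integer translations, so we may assume $\|y\|\le2H$ for all $y\in\cC$.

The sum of the reciprocal squares of the primes is less than $1/2$. Hence at least half of the integer points of $[1,U\vartheta]\times[1,U/\vartheta]$ are primitive. By (L1), only $O(1+c_0^2U^2)$ of these have length less than $c_0U$, and by (P) only $O(1)$ are zeros of $q$. For small $c_0$ we thus have $\sharp\cU\gg U^2$.

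For $u\in\cU$ and $1\le t\le T$, each integer point of $\cC$ equals $x+tu$ for exactly one $x\in\cX$. Consequently
\[
S_\chi(f;\cC)=\frac1{T\,\sharp\cU}\sum_{u\in\cU}\sum_{x\in\cX}\ \sum_{\substack{1\le t\le T\\ x+tu\in\cC}}\chi(f(x+tu)).
\]
By convexity, $t$ runs over an interval. The Fourier transform of this interval at $\zeta\in[-\frac12,\frac12]$ is at most $\min\{T,|\zeta|^{-1}\}$ in absolute value. This majorant is independent of $(u,x)$ and has integral $O(\log p)$. Fourier inversion and~\eqref{eq:restriction} then show that, for some real $\zeta$,
\begin{equation}\label{eq:amplified}
S_\chi(f;\cC)\ll\frac{\log p}{TU^2}\,\fS,\qquad\fS=\sum_{\beta,\gamma\in\F_p}\varrho(\beta,\gamma)\Bigl|\sum_{t=1}^T\exp(2\pi i\zeta t)\chi(t^2+2\beta t+\gamma)\Bigr|.
\end{equation}

We apply H\"older's inequality, followed by~\eqref{eq:first} and Lemma~\ref{lm:moment} with $\nu=2r$. This gives
\[
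\fS\ll(H^2U^2)^{1-\frac1{2r}}\,\fR^{\frac1{4r}}\left(T^{2r}p^2+T^{4r}p\right)^{\frac1{4r}}.
\]
Inserting Lemma~\ref{lm:central} or Lemma~\ref{lm:parabola} and returning to~\eqref{eq:amplified}, we find
\begin{equation}\label{eq:before}
|S_\chi(f;\cC)|\le H^2\Bigl(\frac{T^{-2r}p^2+p}{H^2U^2}\Bigr)^{\frac1{4r}}p^{o(1)}.
\end{equation}

\subsection{Choice of parameters and deriving Theorem~\ref{thm:main}}

We take
\[
T=\bigl\lceil p^{\frac1{2r}}\log p\bigr\rceil.
\]
For large $p$ we have $T\le p^{1/60}$, because $r\ge31$. The hypotheses on $H_1$ and $H_2$ give
\[
U/\vartheta=H_2/T\to\infty\qquad\text{and}\qquad TU^4=H^4/T^3\le p/(\log p)^3.
\]
So~\eqref{eq:param} holds. Since $T^{2r}\ge p$, the bound~\eqref{eq:before} becomes
\[
|S_\chi(f;\cC)|\le H^2\left(pT^2H^{-4}\right)^{\frac1{4r}}p^{o(1)},
\]
which is~\eqref{eq:goal}. This proves Theorem~\ref{thm:main}.

\subsection{Deriving Corollary~\ref{cor:main}}

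Fix an integer $r\ge\max\{31,1/\varepsilon\}$. There are real numbers $h_1,h_2$ with
\[
p^{\frac1r}\le h_i\le H_i\qquad\text{and}\qquad h_1h_2=p^{\frac12+\frac3{4r}}.
\]
Cover $\cC$ with $O(H_1H_2/(h_1h_2))$ disjoint half-open rectangles of sides $h_1$ and $h_2$. By Theorem~\ref{thm:main}, the part of $\cC$ in each of them contributes at most $h_1h_2p^{-1/(8r^2)+o(1)}$. The corollary follows with $\delta=1/(9r^2)$.

\section{Proof of Theorem~\ref{thm:many} and Corollary~\ref{cor:appl}}

\subsection{Restriction to planes}

Put $P=\lceil p^{1/4+\varepsilon/2}\rceil$. There is $\delta_1=\delta_1(\varepsilon)>0$ such that
\begin{equation}\label{eq:square}
\sum_{s,t=1}^P\chi(f(s,t))\ll P^2p^{-\delta_1}
\end{equation}
whenever the quadratic polynomial $f$ is absolutely irreducible or has non-degenerate quadratic part. In the first case this is Corollary~\ref{cor:main}. In the remaining case $f(x)=q(x+\xi)$, and~\eqref{eq:square} is the bound of Chang and Heath-Brown for a non-degenerate binary form over a translated square; see~\cite[Theorem~3 and Lemma~2]{HB16}.

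We claim that there are $y,z\in\{0,1,2\}^n$ such that~\eqref{eq:square} applies to
\[
f_x(s,t)=F(x+sy+tz)
\]
for every $x\in\Z^n$. Let $Q$ be the quadratic part of $F$, and let $B$ be its symmetric bilinear form.

If $Q$ has rank at least $2$, then $Q(y)Q(z)-B(y,z)^2$ is a non-zero polynomial over $\F_p$, of degree at most $2$ in each of the $2n$ coordinates. It is therefore non-zero at some point of $\{0,1,2\}^{2n}$. With this choice, every $f_x$ has non-degenerate quadratic part.

If $Q$ has rank $1$, then $F=\lambda(L^2+2L'+\lambda')$ with linear forms $L$ and $L'$, which are independent by the hypothesis on $F$. We choose coordinate vectors $y,z$ on whose span they remain independent. On that plane, translation by $x$ only adds a multiple of $L$ to $L'$ and alters $\lambda'$. Hence every $f_x$ is absolutely irreducible, and the claim is proved.

\subsection{Deriving Theorem~\ref{thm:many}}

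For $1\le s,t\le P$, translating $\cB$ by $sy+tz$ changes $S_\chi(F;\cB)$ by $O(H_1\cdots H_np^{-\varepsilon/2})$. Averaging over $s$ and $t$, we get
\[
S_\chi(F;\cB)=\frac1{P^2}\sum_{x\in\cB\cap\Z^n}\ \sum_{s,t=1}^P\chi(f_x(s,t))+O(H_1\cdots H_np^{-\varepsilon/2}).
\]
The theorem follows from~\eqref{eq:square}, with $\delta=\min\{\delta_1,\varepsilon/2\}$.

\subsection{Deriving Corollary~\ref{cor:appl}}

A residue class modulo $p$ contains a proportion $O(p^{-1/4})$ of the integers in each side of $\cB$. By the Schwartz--Zippel argument, $F$ vanishes at $O(Np^{-1/4})$ integer points of $\cB$. The first count now follows from Theorem~\ref{thm:many} for the Legendre symbol.

For the second count, recall that the indicator function of the primitive roots is
\[
\frac{\varphi(p-1)}{p-1}\sum_{d\mid p-1}\frac{\mu(d)}{\varphi(d)}\sum_{\chi\text{ of order }d}\chi.
\]
The term $d=1$ gives the main term. By Theorem~\ref{thm:many}, each of the $p^{o(1)}$ other divisors contributes $O(Np^{-\delta})$. Decreasing $\delta$ completes the proof.

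\section{Comments}

For a polynomial of degree $k$ in $n$ variables and a cube of side $H$, the shifts used here produce about $H^{2n}$ lines. Their restrictions are monic polynomials of degree $k$, and the analogue of Lemma~\ref{lm:moment} allows about $p^{k/2}$ exceptions. This suggests that the method should reach $H=p^{1/4+\varepsilon}$ whenever $k\le n$. We have proved the required second moment only for $k=n=2$, and the question of Pierce and Xu in higher degree is not settled here.

For ternary quadratic forms the same count suggests the exponent $1/6$. The obstacle to proving this is Step~3 of Lemma~\ref{lm:central}. The hyperbolas are replaced by projective quadric surfaces, which can have many points even when they lift to $\Z$.

\end{document}
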